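# Edwards–Wilkinson fluctuations for the value of a two-player last passage game

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a zero-sum game in which two players take turns moving a token along a directed lattice with i.i.d. exponential prizes. In dimension $1+1$ we prove that the value of the $n$-move game, divided by $n^{1/4}$, has a nondegenerate Gaussian limit, and that the value function converges to the additive stochastic heat equation. In dimension $1+d$ with $d\ge2$ the value is at most polylogarithmic in $n$. The proofs rest on a stationary version of the game, which turns out to be reversible.

## 1. Introduction

We study a two-player version of directed last passage percolation. Fix $d\ge1$. A *site* is a pair $(t,x)\in\mathbb Z\times\mathbb Z^d$ with $t+x_1+\dots+x_d$ even, and $t$ is its *level*. Each site carries a *prize* $\omega_t(x)$. The prizes are i.i.d. exponential with mean 1 and are visible to both players.

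When the token is at $(t,x)$, it is the turn of player I if $t$ is even and of player II if $t$ is odd. That player collects $\omega_t(x)$ from the opponent and moves the token to a site $(t-1,y)$, where $y\sim x$ is a nearest neighbor. The game stops on level 0, where II pays I a *terminal payoff* $h_0(x)$. The value to player I satisfies

$$
h_t(x)=\begin{cases}\max_{y\sim x}h_{t-1}(y)+\omega_t(x),& t\text{ even},\\[2pt] \min_{y\sim x}h_{t-1}(y)-\omega_t(x),& t\text{ odd}.\end{cases}\tag{1.1}
$$

For $h_0\equiv0$, let $V_n=(-1)^nh_n(x)$ be the value of the $n$-move game to the player who starts. Its law does not depend on $x$. When $d=1$, a rotation turns this into a game on up-right paths in $\mathbb Z_+^2$.

The problem is to find the order of magnitude and the limit law of $V_n$. If one player made every move and kept every prize, the case $d=1$ would be point-to-line last passage percolation, which has Tracy–Widom fluctuations of order $n^{1/3}$ [5]. We show that an opponent changes the universality class: the exponent becomes $1/4$ and the limit is Gaussian. For $d\ge2$ the exponent is $0$.

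The exponential distribution makes (1.1) a Gibbs sampler for a random surface. For $d=1$ this sampler is not of gradient type, and we use no spectral gap estimate. Instead, an exact identity ties the displacement of the optimal play to the prizes collected along it, and an $L^2$ bound gives a law of large numbers for those prizes. Monotonicity then transfers the result from the stationary game to deterministic terminal payoffs.

*Earlier literature.* Zero-sum games with random payoffs on a lattice were introduced by Garnier and Ziliotto [9] as *percolation games*. Attia, Lichev, Mitsche, Saona and Ziliotto [2] treated alternating play on directed graphs. For oriented lattices and bounded i.i.d. payoffs, these works show that the total value is within $O(n^{1/2+\varepsilon})$ of a linear function of $n$. Our payoffs differ from theirs in being unbounded and alternating in sign. To our knowledge, neither the true order of the fluctuations nor a limit law has been found for any alternating lattice game of this type in which both players have choices. On trees, where independence yields a distributional recursion, such games are studied in [1, 8, 17]. Win–lose games on lattices appear in [11].

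The stationary game is the analogue of the stationary corner growth model, and (3.4) below is modeled on the variance formula of [3]. We also use the forward–backward decomposition of Lyons and Zheng [15], Kozlov's method for the environment seen from a walker [13], and martingale approximation. Gibbs samplers for one-dimensional interfaces with a single convex potential are considered in [7, 14]. For $d\ge2$ we follow the strategy of Magazinov and Peled [16], after a decimation in the spirit of [6].

*Notation.* $\mathrm{Exp}(\lambda)$ is the exponential law of rate $\lambda$. We write $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm and $|\cdot|_p$ for the $\ell^p$ norm. For $f$ on $\mathbb Z$ let $\hat f(k)=\sum_xf(x)e^{ikx}$. Let $\nu$ be the uniform probability measure on $[-\pi,\pi]$, and put $\gamma(k)=|1-e^{ik}|^2$. Constants $c,C$ may change from line to line.

## 2. Fluctuations of the value

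### 2.1. The game with a deterministic terminal payoff

**Theorem 2.1.** *Let $d=1$. There is a constant $a\in[1/8,1]$ such that $n^{-1/4}V_n$ converges in distribution to a centered Gaussian variable with variance $\sqrt{8a/\pi}$. All moments converge.*

The constant $a$ is identified in Theorem 2.6. Theorem 2.1 is a special case of a space–time limit. Call two consecutive moves a *round*, and for $d=1$ put $H_T(x)=h_{2T}(2x)$. Let $G_t$ be the centered Gaussian density with variance $at/4$, let $\xi$ be space–time white noise, and set

$$
Z(t,x)=\sqrt{2a}\int_0^t\!\!\int_{\mathbb R}G_{t-s}(x-y)\,\xi(ds,dy).
$$

Then $u(t,\cdot)=G_t*\psi+Z(t,\cdot)$ solves $\partial_tu=\frac a8\partial_x^2u+\sqrt{2a}\,\xi$ with $u(0,\cdot)=\psi$.

**Theorem 2.2.** *Let $d=1$, let $\psi:\mathbb R\to\mathbb R$ be Lipschitz, and take the terminal payoff $H_0(x)=N^{1/4}\psi(x/\sqrt N)$. As $N\to\infty$, the finite-dimensional distributions of*

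$$
N^{-1/4}H_{\lfloor Nt\rfloor}(\lfloor\sqrt N x\rfloor),\qquad t>0,\ x\in\mathbb R,
$$

*converge to those of $u$, together with all moments.*

**Theorem 2.3.** *Let $d\ge2$. For every $p<\infty$ we have $\|V_n\|_p\le C_{p,d}(\log n)^{5/2}$ for all $n\ge2$.*

**Remark 2.4.** We have no closed form for $a$, and we do not expect the power $5/2$ to be optimal. All our proofs use the exponential law of the prizes.

### 2.2. The stationary game

Let $d=1$. Of the two positions $x$ and $x+1$, one belongs to level $t-1$ and the other to level $t$. The *gap* $g_t(x)$ is the value of $h$ at the site on the even level minus its value at the site on the odd level.

**Proposition 2.5.** *There is a random solution $h$ of (1.1) on all levels $t\in\mathbb Z$, with $h_0(0)=0$, that has the following properties. Here $\mathcal F_t$ is generated by the differences of $h$ between sites on levels $\le t$.*

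(a) *For each $t$ the gaps $g_t(x)$, $x\in\mathbb Z$, are i.i.d. $\mathrm{Exp}(1/2)$. The prizes on levels $>t$ are i.i.d. $\mathrm{Exp}(1)$ and independent of $\mathcal F_t$.*

(b) *The law of the differences of $h$ is invariant under $x\mapsto-x$, under $t\mapsto-t$, and under translation by $(2,0)$ and $(0,2)$. It is ergodic under the last of these.*

The *optimal play* from a site follows the maximizers and minimizers in (1.1), which are a.s. unique. For the play from $(2T,2x)$, let $2(x+X_s)$ be the position after $s$ rounds and let $Y_s$ be the prize at that site. The law of $(X_s,Y_s)_{s\ge0}$ does not depend on $(T,x)$ and is invariant under $X\mapsto-X$. Put $A_T=\sum_{s<T}Y_s$, the total collected by player I in $T$ rounds.

**Theorem 2.6.** *There is a constant $a\in[1/8,1]$ such that $A_T/T\to a$ almost surely and in $L^1$. Moreover $X_T/\sqrt T$ converges in distribution to a centered Gaussian variable with variance $a/4$.*

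For real $s\ge0$, let $p_s$ be the transition function of the continuous-time simple random walk determined by

$$
\hat p_s=q_s:=e^{-as\gamma/8}.
$$

**Theorem 2.7.** *Fix finitely many points $(t_i,x_i)$ with $t_i>0$. Put $T_i=\lfloor Nt_i\rfloor$, $y_i=\lfloor\sqrt Nx_i\rfloor$ and*

$$
Z_i^N=N^{-1/4}\Big(H_{T_i}(y_i)-\sum_yp_{T_i}(y_i-y)H_0(y)\Big).
$$

*Let $E_N\in\mathcal F_0$ satisfy $\liminf\mathbb P(E_N)>0$. Under $\mathbb P(\,\cdot\mid E_N)$, the vector $(Z_i^N)_i$ converges in distribution to $(Z(t_i,x_i))_i$.*

The conditioning in this statement is what lets us pass to deterministic terminal payoffs.

## 3. Reversibility and exact identities

In Sections 3–5 we take $d=1$.

*Proof of Proposition 2.5.* Passing from levels $(t-1,t)$ to levels $(t,t+1)$ replaces $h_{t-1}(x)$ by $h_{t+1}(x)$. By (1.1), for either parity of $t$, the two gaps $g,g'$ adjacent to $x$ become

$$
g-g\wedge g'+\omega_{t+1}(x),\qquad g'-g\wedge g'+\omega_{t+1}(x).
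$$

If $g,g'$ are independent $\mathrm{Exp}(1/2)$, then $g\wedge g'$ is $\mathrm{Exp}(1)$ and independent of $g-g'$. So the update resamples the pair given its difference, and is reversible for the product measure.

Give $g_0$ the product law, and run the alternating updates forward and backward in $t$ with independent $\mathrm{Exp}(1)$ variables. Each update preserves the differences on the level it shares with the previous pair, so the gaps determine a field $h$. Reversibility gives (a) and the invariances in (b). The differences of $h$ are a spatially shift-equivariant function of i.i.d. variables, which gives ergodicity. ∎

The increments $\eta_T(x)=H_T(x+1)-H_T(x)$, $x\in\mathbb Z$, are therefore i.i.d. with density $\frac14e^{-|y|/2}$ and variance 8. For $f$ with exponential tails write

$$
H_T(f)=\sum_xf(x)H_T(x),\qquad \Delta_T(f)=H_T(f)-H_0(f),\qquad D_T(x)=H_T(x)-H_0(x).
$$

Summation by parts gives

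$$
\mathbb EH_T(f)^2=8\int|\hat f|^2\gamma^{-1}\,d\nu\qquad\text{if }\textstyle\sum_x f(x)=0.\tag{3.1}
$$

Put $w_T(x)=\omega_{2T}(2x)$ and $\tilde w_T(x)=H_T(x)-\max_\pm h_{2T+1}(2x\pm1)$. Then $H_T(x)-H_{T-1}(x)=w_T(x)-\tilde w_{T-1}(x)$, so

$$
\Delta_T(f)=W_T(f)-\widetilde W_T(f),\tag{3.2}
$$

where

$$
W_T(f)=\sum_{s=1}^T\sum_xf(x)(w_s(x)-1),\qquad \widetilde W_T(f)=\sum_{s=0}^{T-1}\sum_xf(x)(\tilde w_s(x)-1).
$$

The reflection $t\mapsto2T-t$ preserves the law of the differences. It exchanges $W_T$ with $\widetilde W_T$ and $H_0$ with $H_T$. Thus each of $W_T,\widetilde W_T$ is a weighted sum of i.i.d. variables, although the two are dependent. In particular,

$$
\mathbb E\Delta_T(f)^2\le4T|f|_2^2,\qquad \|D_T(0)\|_p\le C_pT^{1/4}.\tag{3.3}
$$

For the second bound, take $f$ uniform on $\ell=\lceil\sqrt T\rceil$ consecutive points starting at 0. Then $\|\Delta_T(f)\|_p\le C_p\sqrt{T/\ell}$ and $\|H_s(f)-H_s(0)\|_p\le C_p\sqrt\ell$ for $s=0,T$.

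Define

$$
\Psi_T(k)=\mathbb E\sum_{s<T}Y_s\cos(kX_s),\qquad \tau_y=2|\eta_0(y)|+4,
$$

and note that $\mathbb E\tau_y=8$. The symbol $\sum_0^x$ means $\sum_{0\le y<x}$ for $x\ge0$ and $-\sum_{x\le y<0}$ for $x<0$.

**Proposition 3.1.** *Let $F:\mathbb Z\to\mathbb C$ and $f(x)=F(x)-F(x-1)$. For the play from $(2T,0)$,*

$$
\mathbb E\sum\nolimits_0^{X_T}F(y)\tau_y=\mathbb E\sum_{s<T}f(X_s)Y_s.\tag{3.4}
$$

*For real $f,f'$ with exponential tails,*

$$
\mathbb E\,\Delta_T(f)\Delta_T(f')=2\int\hat f\,\overline{\hat f'}\,\Psi_T\,d\nu.\tag{3.5}
$$

*Proof.* The variable $D=D_T(0)$ is a Lipschitz, piecewise linear function of finitely many prizes and increments $\eta_0(y)$. Almost everywhere,

$$
\frac{\partial D}{\partial w_{T-s}(y)}=\mathbf 1\{X_s=y\},\qquad \frac{\partial D}{\partial\eta_0(y)}=\mathbf 1\{0\le y<X_T\}-\mathbf 1\{X_T\le y<0\}.
$$

For Lipschitz $\phi$, integration by parts gives

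$$
\mathbb E[(w-1)\phi(w)]=\mathbb E[w\phi'(w)],\qquad \mathbb E[\eta\phi(\eta)]=\mathbb E[(2|\eta|+4)\phi'(\eta)].
$$

The reflection changes the sign of $D$. Hence, by (3.2),

$$
\mathbb E[D\,\Delta_T(f)]=2\,\mathbb E[D\,W_T(f)]=2\,\mathbb E\sum_{s<T}f(X_s)Y_s .
$$

With translation invariance and Parseval's identity, this proves (3.5).

For (3.4) we may assume that $F$ has finite support, since $|X_s|\le s$. Then $\Delta_T(f)=\sum_yF(y)(\eta_0(y)-\eta_T(y))$. Using the reflection once more,

$$
\mathbb E[D\,\Delta_T(f)]=2\sum_yF(y)\,\mathbb E[D\eta_0(y)]=2\,\mathbb E\sum\nolimits_0^{X_T}F(y)\tau_y. \qquad∎
$$

Next we need crude bounds that hold for all plays. From a fixed site on an even level, player I can visit at most $3^T$ sequences of sites in $T$ rounds. Over these sequences, let $M_T$ and $M_T^-$ be the largest and smallest sum of prizes, and let $K_T(\delta)$ be the largest number of prizes below $\delta<1$. A union bound gives $\mathbb Ee^{M_T/2}\le6^T$, $\mathbb Ee^{-7M_T^-}\le(3/8)^T$ and $\mathbb E\delta^{-K_T(\delta)}\le6^T$. Consequently

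$$
\sup_T\|M_T/T\|_p<\infty,\qquad \mathbb P(M_T^-\le T/8)\le e^{-cT},\qquad \mathbb EK_T(\delta)\le\frac{T\log6}{\log(1/\delta)}.\tag{3.6}
$$

Also $\limsup M_T/T<\infty$ a.s., and $|\Psi_T|\le CT$.

**Lemma 3.2.** *For every $\lambda>0$ there is $C_\lambda$ such that $\mathbb E\cosh(\lambda X_T/\sqrt N)\le C_\lambda$ for all $T\le N$.*

*Proof.* Let $\Phi(x)=\cosh(\lambda x/\sqrt N)$ and $m_T=\mathbb E\Phi(X_T)$. Apply (3.4) with $F(y)=\Phi(y+1)-\Phi(y)$. Every term of the signed sum is nonnegative, $\tau_y\ge4$, and $f\le C\Phi/N$. Therefore

$$
m_T\le1+\frac CN\,\mathbb E\sum_{s<T}\Phi(X_s)Y_s .
$$

Split the rounds into blocks of length $B=\lceil\sqrt N\rceil$. On the block starting at $jB<T$ we have $\Phi(X_s)\le e^{2\lambda}\Phi(X_{jB})$. The prizes collected in this block sum to at most $M^*$, a maximum of at most $2N+1$ copies of $M_B$. Since $\Phi(X_{jB})\le e^{\lambda\sqrt N}$,

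$$
\mathbb E[\Phi(X_{jB})M^*]\le\beta B\,m_{jB}+2(2N+1)e^{\lambda\sqrt N}\,6^Be^{-\beta B/2}.
$$

For $\beta=\beta(\lambda)$ large the last term is bounded. Thus $m_T\le1+(CB/N)\sum_{jB<T}m_{jB}$, and the discrete Gronwall inequality finishes the proof. ∎

Fix $m\ge1$ and $f$. Define the increments and drifts

$$
\Delta^{(i)}=H_{(i+1)m}(f)-H_{im}(f),\qquad b^{(i)}=\mathbb E[\Delta^{(i)}\mid\mathcal F_{2im}].
$$

The drift $b^{(i)}$ is a function of $\eta_{im}$.

**Lemma 3.3.** *For $L\ge2$,*

$$
\mathbb E\big(b^{(0)}\big)^2=\mathbb E\Delta_m(f)^2-\tfrac12\mathbb E\Delta_{2m}(f)^2,\tag{3.7}
$$

$$
\mathbb E\Big(\sum_{i=1}^{L-1}b^{(i)}\Big)^2\le L\,\mathbb E\Delta_m(f)^2-\mathbb E\Delta_{Lm}(f)^2.\tag{3.8}
$$

*Proof.* By reflection, the conditional expectation of $\Delta^{(i)}$ given the differences on levels $\ge2(i+1)m$ is $-b^{(i+1)}$. So for $i<j$,

$$
\mathbb E\Delta^{(i)}\Delta^{(j)}=\mathbb E\Delta^{(i)}b^{(j)}=-\mathbb Eb^{(i+1)}b^{(j)}.
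$$

The right side of (3.8) therefore equals $2\sum_{1\le i\le j\le L-1}\mathbb Eb^{(i)}b^{(j)}$. This proves (3.8), and the case $L=2$ gives (3.7). ∎

## 4. Proofs for the stationary game

### 4.1. The environment seen from the token

Let $\Xi_T(x)$ be the array of differences of $h$ on levels strictly below $2T$, viewed from $(2T,2x)$. These arrays have a common law $\mathbf P$, and $\Xi_T(x)$ generates $\mathcal F_{2T-1}$. The array determines the next round of optimal play, and the array at the new position is $S\,\Xi_T(x)$ for a fixed measurable map $S$. The prize $Y_1$ is a function of the initial array, and $Y_{s+1}=Y_1\circ S^s$.

**Lemma 4.1.** *There is an $S$-invariant probability measure $\mathbf Q\ll\mathbf P$.*

*Proof.* Let $n_s$ be the number of sites on level $2s$ whose optimal play passes through $(0,0)$. By translation invariance, for bounded measurable $\phi$,

$$
\mathbb E\phi(S^s\Xi_0(0))=\mathbb E[n_s\,\phi(\Xi_0(0))].
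$$

So $\mathbf P\circ S^{-s}$ has density $\rho_s=\mathbb E[n_s\mid\mathcal F_{-1}]$. In the same way, $\mathbb E[n_s\mathbf 1\{w_0(0)<\delta\}]=\mathbb P(Y_s<\delta)$.

We first bound the weighted densities $\sigma_s=\mathbb E[n_sw_0(0)\mid\mathcal F_{-1}]$. Let $f=\mathbf 1_{[1,\ell]}$. For $1\le r\le T$ and $T<y\le\ell-T$, integration by parts shows that

$$
\sigma^{r,y}:=\mathbb E\big[\Delta_T(f)(w_r(y)-1)\mid\mathcal F_{2r-1}\big]
$$

is a translate of $\sigma_{T-r}$. The variables $\sigma^{r,y}(w_r(y)-1)$ are orthogonal. Their sum $U$ satisfies

$$
\mathbb E[U\Delta_T(f)]=\mathbb EU^2=(\ell-2T)\sum_{s<T}\mathbb E\sigma_s^2 .
$$

By Cauchy–Schwarz and (3.3), $\mathbb EU^2\le4T\ell$. Letting $\ell\to\infty$ gives

$$
\sum_{s<T}\mathbb E\sigma_s^2\le4T.
$$

Now $n_s\le\delta^{-1}n_sw_0(0)+n_s\mathbf 1\{w_0(0)<\delta\}$. Hence $T^{-1}\sum_{s<T}\rho_s$ is bounded by the sum of two functions: one has $L^2$ norm at most $2/\delta$, and by (3.6) the other has $L^1$ norm at most $\log6/\log(1/\delta)$. These averages are therefore uniformly integrable. Any weak $L^1$ limit point is the density of an $S$-invariant probability measure. ∎

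**Lemma 4.2.** *If $B=S^{-1}B$, then $\mathbf P(B)\in\{0,1\}$.*

*Proof.* Color the site $(2T,2x)$ by $I_T(x)=\mathbf 1_B(\Xi_T(x))$. Colors are constant along optimal plays. Call $x$ an *interface* on level $2T$ if $I_T(x)\ne I_T(x+1)$. The probability $\iota$ of this event does not depend on $(T,x)$.

Let $2e(x)$ be the position on level 0 of the play from $(2T,2x)$. Plays do not cross, so $e$ is nondecreasing, and $|e(x)-x|\le T$. Let $J(x)$ count the interfaces on level 0 in $[e(x),e(x+1))$. Summing over a long interval shows that $\mathbb EJ(0)=\iota$. Since $J(0)\ge\mathbf 1\{I_T(0)\ne I_T(1)\}$ and the two sides have the same mean, $J(0)\le1$ a.s.

Suppose $\iota>0$, and choose $T$ with $(2T+1)\iota>1$. With positive probability $[-T,T]$ then contains two interfaces on level 0. This event belongs to $\mathcal F_{-1}$.

Given $\mathcal F_{t-1}$, the values of $h_t$ are known values plus or minus independent exponentials. So every finite pattern of signs of the increments of $h_t$ has positive conditional probability. These signs determine the moves from level $t+1$. Applying this for $t=0,\dots,2T-1$ shows that, given $\mathcal F_{-1}$, with positive probability the play from $(2T,0)$ always moves left and the play from $(2T,2)$ always moves right. Then $J(0)\ge2$ with positive probability, a contradiction.

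So $I_0$ is a.s. constant in space. By ergodicity it is deterministic. ∎

Lemma 4.2 shows that $\mathbf Q$ is ergodic, and that invariant sets of full $\mathbf Q$-measure have full $\mathbf P$-measure. Thus, for nonnegative observables, Birkhoff's theorem holds $\mathbf P$-a.s., with the $\mathbf Q$-mean as limit. Define

$$
a=\int Y_1\,d\mathbf Q.
$$

Then $A_T/T\to a$ a.s. Since $M_T^-\le A_T\le M_T$, (3.6) shows that $1/8\le a<\infty$ and that the convergence holds in $L^1$.

By (3.5), (3.8) with $m=1$, and $\Psi_1=1$, we have $\int|\hat f|^2(L-\Psi_L)\,d\nu\ge0$. Taking $f=\mathbf 1_{[1,r]}$ and letting $r\to\infty$ gives $\mathbb EA_L=\Psi_L(0)\le L$. Hence $a\le1$. This proves the first assertion of Theorem 2.6.

### 4.2. The displacement of the token

The next lemma completes the proof of Theorem 2.6.

**Lemma 4.3.** *Fix $K$. Uniformly in $T\le KN$ and $0<|k|\le K/\sqrt N$, as $N\to\infty$,*

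$$
\mathbb E\cos(kX_T)=q_T(k)+o(1),\qquad \Psi_T(k)=\frac{8(1-q_T(k))}{\gamma(k)}+o(N).
$$

*Proof.* By changing $N$ and $K$ we may assume $T\le N$. Write $\varphi_T=\mathbb E\cos(kX_T)$.

We first replace $Y_s$ by $a$ in $\Psi_T$. Let $\Gamma_m=|m^{-1}\sum_{j=1}^mY_j-a|$ and $\varepsilon_m=\int\Gamma_m\,d\mathbf Q$. The $L^1$ ergodic theorem gives $\varepsilon_m\to0$. For fixed $m$, the average $N^{-1}\sum_{s<N}\Gamma_m\circ S^s$ converges to $\varepsilon_m$ $\mathbf P$-a.s., and in $L^1(\mathbf P)$ by (3.6).

Compare the two sums

$$
\sum_{s<T}\cos(kX_s)(Y_s-a)\qquad\text{and}\qquad\sum_{s<T}\cos(kX_s)\,\frac1m\sum_{j=1}^m(Y_{s+j}-a).
$$

The coefficients of $Y_r-a$ differ by at most $m|k|$ for $m\le r<T$. They differ by at most 2 for $r<m$ and for $T\le r<T+m$. Since $\mathbb EA_T=aT+o(T)$, the expected difference of the sums is $o(N)$. The second sum is at most $\sum_{s<N}\Gamma_m\circ S^s$ in absolute value. Letting $N\to\infty$ and then $m\to\infty$ gives

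$$
\Psi_T(k)=a\sum_{s<T}\varphi_s+o(N).\tag{4.1}
$$

Next apply (3.4) with $F(y)=e^{iky}$, and multiply by $e^{ik}-1$. With $R(x)=\sum_0^xe^{iky}(\tau_y-8)$ we get

$$
8(\varphi_T-1)=-\gamma\,\Psi_T-(e^{ik}-1)\,\mathbb ER(X_T).
$$

Doob's inequality gives $\|\max_{|x|\le r}|R(x)|\|_2\le C\sqrt r$, and Lemma 3.2 gives $\mathbb P(|X_T|>N^{3/4})\le CN^{-1/2}$. Hence $\mathbb E|R(X_T)|\le CN^{3/8}$. Together with (4.1), this yields

$$
\varphi_T=1-\frac{a\gamma}8\sum_{s<T}\varphi_s+o(1).
$$

The sequence $q_T$ satisfies the same relation, and $\gamma\le K^2/N$. Gronwall's inequality gives $\varphi_T=q_T+o(1)$. Substituting this in (4.1) proves the second formula. ∎

### 4.3. Gaussian fluctuations

*Proof of Theorem 2.7.* Fix real numbers $c_i$. We approximate $\sum_ic_iZ_i^N$ by a martingale, using parameters $\delta>0$ and $J,m\in\mathbb N$. The limits are taken in the order $N\to\infty$, $m\to\infty$, $J\to\infty$, $\delta\to0$. Put

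$$
L=\lfloor N/(Jm)\rfloor,\qquad \ell=Lm,\qquad n_i=\lfloor Jt_i\rfloor,
$$

$$
f_j^i(y)=p_{(n_i-j)\ell+\delta N}(y_i-y)\quad(0\le j\le n_i),\qquad f_j=\sum_{i:\,n_i\ge j}c_if_j^i .
$$

The Fourier transforms of these functions are bounded by $Cq_{\delta N}$. This justifies dominated convergence below, after the substitution $k=\kappa/\sqrt N$.

*Step 1: smoothing.* We use (3.1), (3.3) and the bound $\int(1-q_s)^2\gamma^{-1}d\nu\le C\sqrt s$. They show that for large $N$,

$$
\big\|N^{1/4}Z_i^N-H_{n_i\ell}(f^i_{n_i})+H_0(f_0^i)\big\|_2^2\le C\sqrt{N(\delta+1/J)}.
$$

*Step 2: the drift is linear.* Let $f$ be one of the $f_j^i$, and put $f'=p_\ell*f-f$. Since $\sum_xf'(x)=0$, reflection gives

$$
\mathbb E[\Delta_\ell(f)H_0(f')]=-\tfrac12\mathbb E[\Delta_\ell(f)\Delta_\ell(f')].
$$

Expanding the square and using (3.1), (3.5) and (3.7), we obtain

$$
\big\|\mathbb E[H_\ell(f)\mid\mathcal F_0]-H_0(p_\ell*f)\big\|_2^2=\int|\hat f|^2\Big(2q_\ell\Psi_\ell-\Psi_{2\ell}+\frac{8(1-q_\ell)^2}{\gamma}\Big)d\nu .
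$$

The bracket is $O(N)$ uniformly in $k$. By Lemma 4.3 it is $o(N)$ at $k=\kappa/\sqrt N$, because $2q(1-q)-(1-q^2)+(1-q)^2=0$. So the integral is $o(\sqrt N)$.

Since $p_\ell*f_j^i=f_{j-1}^i$, telescoping gives

$$
\sum_ic_i\big(H_{n_i\ell}(f_{n_i}^i)-H_0(f_0^i)\big)=\sum_{j\ge1}\Theta_j+o(N^{1/4})\quad\text{in }L^2,
$$

where $\Theta_j=H_{j\ell}(f_j)-\mathbb E[H_{j\ell}(f_j)\mid\mathcal F_{2(j-1)\ell}]$. The sum has $O(J)$ nonzero terms.

*Step 3: localizing the martingale.* Use the notation of Lemma 3.3 with $f=f_j$, shifted in time to start at round $(j-1)\ell$. Put $\zeta_{j,r}=\Delta^{(r)}-b^{(r)}$ for $0\le r<L$. Then

$$
R_j:=\Theta_j-\sum_{r<L}\zeta_{j,r}
$$

equals $\sum_{r=1}^{L-1}b^{(r)}$ minus its conditional expectation given $\mathcal F_{2(j-1)\ell}$. The $R_j$ are martingale differences. By (3.8) and (3.5),

$$
\mathbb E\Big(\sum_jR_j\Big)^2\le2\sum_j\int|\hat f_j|^2(L\Psi_m-\Psi_\ell)\,d\nu .
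$$

At $k=\kappa/\sqrt N$ we have $L\Psi_m/N\to\mathbb EA_m/(mJ)$, while Lemma 4.3 gives $\Psi_\ell/N\to a/J+O(\kappa^2/J^2)$. Therefore

$$
\limsup_{N\to\infty}N^{-1/2}\,\mathbb E\Big(\sum_jR_j\Big)^2\le C_\delta\Big(\Big|\frac{\mathbb EA_m}m-a\Big|+\frac1J\Big).
$$

*Step 4: the central limit theorem.* The $O(N)$ variables $\zeta_{j,r}$, in time order, are martingale differences. Each is a time shift of $\sum_xf_j(x)\chi(x)$, where

$$
\chi(x)=D_m(x)-\mathbb E[D_m(x)\mid\mathcal F_0].
$$

The variable $\chi(x)$ is centered and has all moments. It depends only on increments $\eta_0$ and prizes within distance $m$ of $x$. Since $|f_j|_\infty$ and $|f_j|_2^2$ are $O(N^{-1/2})$, this finite range of dependence gives $\mathbb E\zeta_{j,r}^4=O(N^{-1})$. So Lyapunov's condition holds for $N^{-1/4}\sum\zeta_{j,r}$.

The conditional variance of $\zeta_{j,r}$ is a time shift of

$$
\sum_{|x-y|\le2m}f_j(x)f_j(y)\,\mathbb E[\chi(x)\chi(y)\mid\eta_0].
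$$

Its variance is at most $C_m|f_j|_4^4=O(N^{-3/2})$, again by finite range. Thus the sum of the conditional variances differs from its mean by $O(N^{1/4})$ in $L^2$. By (3.7) and (3.5),

$$
\mathbb E\zeta_{j,r}^2=\int|\hat f_j|^2\Psi_{2m}\,d\nu=\mathbb EA_{2m}\,|f_j|_2^2+o(N^{-1/2}).
$$

So the sum of the conditional variances, divided by $\sqrt N$, converges in probability to

$$
v=\frac{\mathbb EA_{2m}}m\cdot\frac1J\sum_{j\ge1}\int\Big(\sum_{i:\,n_i\ge j}c_i\,G_{(n_i-j)/J+\delta}(x_i-y)\Big)^2dy .
$$

A martingale array that satisfies Lyapunov's condition, and whose summed conditional variances converge in probability to a constant $v$, is asymptotically normal with variance $v$ [10, Corollary 3.1]. As $m\to\infty$, $J\to\infty$ and $\delta\to0$, the constant $v$ tends to $\operatorname{Var}\sum_ic_iZ(t_i,x_i)$.

Finally, conditioning on $E_N\in\mathcal F_0$ preserves the martingale property and the conditional variances. It multiplies all the error bounds by at most a constant. The Cramér–Wold device completes the proof. ∎

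## 5. Proofs for deterministic terminal payoffs

Write $H_T(y)[\phi]$ for the value with terminal payoff $\phi$, using the prizes of the stationary game above level 0. This is nondecreasing in $\phi$ and commutes with the addition of constants. The symbol $H_0$ continues to denote the stationary terminal payoff.

We may assume $\psi(0)=0$. Let $\Lambda$ be the Lipschitz constant of $\psi$, and put

$$
\psi_N(y)=N^{1/4}\psi(y/\sqrt N),\qquad \varepsilon=(\Lambda+1)N^{-1/4}.
$$

Take $N$ so large that $\varepsilon\le1/2$.

For $z\ne0$, the outward increment $H_0(z)-H_0(z-\operatorname{sgn}z)$ equals $U_z-U_z'$, where $U_z,U'_z$ are two of the gaps $g_0$. All these variables are i.i.d. $\mathrm{Exp}(1/2)$ and $\mathcal F_0$-measurable. For an integer $K\ge0$, define $\phi^K\ge H_0$ by replacing $U_z$ with $(1+\varepsilon)U_z$ for all $|z|>K\sqrt N$.

**Lemma 5.1.** *Fix $b$. For all $p,\lambda<\infty$, uniformly in $K$, $T\le bN$ and $|y|\le b\sqrt N$,*

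$$
\big\|H_T(y)[\phi^K]-H_T(y)[H_0]\big\|_p\le C_{p,\lambda}N^{1/4}e^{-\lambda K}.
$$

*Proof.* Let $I_j=\{z:j\sqrt N<|z|\le(j+1)\sqrt N\}$. For $j\ge K$ and $s\in[0,1]$, define $\phi_{j,s}$ by multiplying $U_z$ by $1+\varepsilon$ on $I_K\cup\dots\cup I_{j-1}$ and by $1+s\varepsilon$ on $I_j$. These payoffs interpolate between $H_0$ and $\phi^K$.

The derivative of the value in $s$ is the derivative of $\phi_{j,s}$ at the endpoint of the optimal play. Therefore

$$
0\le\partial_sH_T(y)[\phi_{j,s}]\le\varepsilon\sum_{z\in I_j}U_z\cdot\mathbf 1_{B_{j,s}},
$$

where $B_{j,s}$ is the event that this endpoint lies outside $[-j\sqrt N,j\sqrt N]$.

The likelihood ratio of $(1+s\varepsilon)U$ with respect to $U$ has second moment $(1-s^2\varepsilon^2)^{-1}$. So the law of $\phi_{j,s}$ has a density with respect to that of $H_0$ whose $L^2$ norm is at most $e^{C(j+1)}$. By Cauchy–Schwarz and Lemma 3.2,

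$$
\mathbb P(B_{j,s})\le e^{C(j+1)}\,\mathbb P(|y+X_T|>j\sqrt N)^{1/2}\le C_{\lambda'}e^{-\lambda'j}
$$

for every $\lambda'$. Also $\|\varepsilon\sum_{z\in I_j}U_z\|_{2p}\le C_pN^{1/4}$. Apply Hölder's inequality, integrate in $s$, and sum over $j\ge K$. ∎

*Proof of Theorem 2.2.* The variables $\beta_z=\varepsilon+U'_z-(1+\varepsilon)U_z$ satisfy $\mathbb Ee^{\varepsilon\beta_z/12}\le1$. By the maximal inequality for supermartingales, their partial sums along a half-line satisfy

$$
\mathbb P\Big(\sup\sum\beta_z>r\Big)\le e^{-\varepsilon r/12}.\tag{5.1}
$$

For $|z|>K\sqrt N$, the outward increment of $\psi_N-\phi^K$ is at most $\beta_z$.

*Moments.* Taking $K=0$ in (5.1) shows that $\|\sup_y(\psi_N(y)-\phi^0(y))\|_p\le C_pN^{1/4}$. By monotonicity, Lemma 5.1 and (3.3), the positive part of $N^{-1/4}H_{T_i}(y_i)[\psi_N]$ is bounded in every $L^p$. Dilating $U'_z$ in place of $U_z$ gives the same bound for the negative part. It therefore remains to prove convergence in distribution.

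*Convergence in distribution.* Fix $\delta>0$ and $K\ge1$. Let $E_N\in\mathcal F_0$ be the event on which both of the following hold:

- $|H_0(y)-\psi_N(y)|\le\delta N^{1/4}$ for all $|y|\le K\sqrt N$;
- on each side of this interval, the outward partial sums of $\beta_z$ never exceed $\delta N^{1/4}$.

The two conditions are independent. By (5.1), the second has probability at least $(1-e^{-\delta/12})^2$. For the first, use Donsker's theorem, the Cameron–Martin formula and the Brownian small ball estimate, noting that $\int_{-K}^K(\psi')^2\le2\Lambda^2K$. Together these give

$$
\liminf_{N\to\infty}\mathbb P(E_N)\ge c_\delta e^{-C_\delta K}.\tag{5.2}
$$

On $E_N$ we have $\psi_N\le\phi^K+2\delta N^{1/4}$ everywhere. Hence, on $E_N$,

$$
N^{-1/4}H_{T_i}(y_i)[\psi_N]\le Z_i^N+\mu_i^N+3\delta+\mathcal R_i,
$$

where $\mu_i^N=N^{-1/4}(p_{T_i}*\psi_N)(y_i)$ converges to $\mu_i=(G_{t_i}*\psi)(x_i)$, and

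$$
N^{1/4}\mathcal R_i=H_{T_i}(y_i)[\phi^K]-H_{T_i}(y_i)[H_0]+\sum_{|y|>K\sqrt N}p_{T_i}(y_i-y)\,|H_0(y)-\psi_N(y)| .
$$

Lemma 5.1 and the tails of $p_{T_i}$ give $\mathbb E\mathcal R_i\le C_\lambda e^{-\lambda K}$ for every $\lambda$. Choose $\lambda>C_\delta$. By (5.2) and Markov's inequality,

$$
\lim_{K\to\infty}\limsup_{N\to\infty}\mathbb P(\mathcal R_i>\delta\mid E_N)=0 .
$$

The values $H_{T_i}(y_i)[\psi_N]$ are independent of $E_N$. Apply Theorem 2.7 and then let $K\to\infty$. For all real $r_i$ we obtain

$$
\limsup_{N\to\infty}\mathbb P\big(N^{-1/4}H_{T_i}(y_i)[\psi_N]\ge r_i\ \ \forall i\big)\le\mathbb P\big(Z(t_i,x_i)+\mu_i\ge r_i-5\delta\ \ \forall i\big).
$$

Dilating $U'_z$ in place of $U_z$ gives the corresponding lower bound, with $r_i+5\delta$ on the right. Let $\delta\to0$. ∎

*Proof of Theorem 2.1.* We have $V_{2N}=H_N(0)[0]$, and

$$
\operatorname{Var}Z(1,0)=2a\int_0^1(\pi as)^{-1/2}ds=4\sqrt{a/\pi}.
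$$

Theorem 2.2 gives the claim for even $n=2N$.

Deleting the last move changes the value by at most the largest prize within reach on level 1. So, in every dimension, $V_n$ and $V_{n-1}$ can be coupled with

$$
\|V_n-V_{n-1}\|_p\le C_p\log n.\tag{5.3}
$$

This handles odd $n$. ∎

## 6. Proof in higher dimensions

Let $d\ge2$, and let $\mathbb T=(\mathbb Z/L\mathbb Z)^d$ with $L$ a multiple of 8. For $\phi:\mathbb T\to\mathbb R$ and an edge $e$, let $g_e$ be the value at the even endpoint minus the value at the odd endpoint. On functions modulo constants, define the probability measure

$$
\mu(d\phi)\propto\exp\Big(-\sum_{x\text{ even}}\phi(x)+\sum_{x\text{ odd}}\phi(x)\Big)\prod_e\mathbf 1\{g_e>0\}\,d\phi .
$$

This measure is log-concave. The exponent equals $-\frac1{2d}\sum_eg_e$, and by homogeneity $\frac1{2d}\sum_eg_e$ has the Gamma distribution with shape $L^d-1$. In particular $\mathbb E_\mu g_e\le2$.

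Given the odd values, each even value is the maximum of its neighbors plus an independent $\mathrm{Exp}(1)$ variable. The symmetric statement holds for odd values. Thus (1.1) is the checkerboard Gibbs sampler for $\mu$.

We use the following inequality [16, Theorem 1.1]. If $X$ has a log-concave density $e^{-F}$, then for every vector $v$ and every $t>0$,

$$
\operatorname{Var}\langle v,X\rangle\le Ct\;\mathbb P\big(\langle v,(\operatorname{Hess}F(X))^{-1}v\rangle\le t\big)^{-3},\tag{6.1}
$$

with $C$ universal. For singular $Q$ we read $\langle v,Q^{-1}v\rangle$ as $\sup_\chi\langle v,\chi\rangle^2/\langle\chi,Q\chi\rangle$. This case follows by adding a small quadratic term to $F$ and letting it tend to zero.

**Proposition 6.1.** *For all $x,y\in\mathbb T$ we have $\mathbb E_\mu(\phi(x)-\phi(y))^2\le C(\log L)^3$.*

*Proof.* The Hessian for $\mu$ vanishes almost everywhere, so we first integrate out some variables. Cover $\mathbb T$ by the *boxes* $4z+\{0,\dots,4\}^d$, and integrate out their interiors. The remaining values, with one of them pinned, have a log-concave density $e^{-F}$. On its support, $F$ is a linear function minus $\sum_B\log Z_B$. Here $Z_B(b)$ is the integral over the interior of $B$ with boundary values $b$.

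*Step 1: conductances.* We use standard facts about log-supermodular densities [12]. They are stable under marginalization and conditioning, increasing functions are positively correlated, and conditional expectations of increasing functions are increasing.

The integrand of $Z_B$ is log-supermodular in all its variables, so $Z_B$ is log-supermodular. It is smooth off the hyperplanes $\{b(x)=b(y)\}$. Also $\log Z_B(b+s\mathbf 1)$ is affine in $s$. Therefore, almost everywhere,

$$
\langle\chi,\operatorname{Hess}F\,\chi\rangle=\sum_B\sum_{\{x,y\}\subset\partial B}c_B(x,y)(\chi(x)-\chi(y))^2,\qquad c_B(x,y)=\partial_x\partial_y\log Z_B\ge0 .
$$

Let $x$ be the center of a face of $B$. It is even and has a single interior neighbor $x'$. All other neighbors of $x'$ are interior, and one of them is the center $o$ of $B$. Let $A_x$ be the event that $\phi>b(x)$ at all these other neighbors. Integrating out $\phi(x')$ and $\phi(y')$ shows that, for distinct face centers $x,y$,

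$$
c_B(x,y)=\operatorname{Cov}_b(\mathbf 1_{A_x},\mathbf 1_{A_y})\ge\operatorname{Cov}_b\big(\mathbb P_b(A_x\mid\phi(o)),\,\mathbb P_b(A_y\mid\phi(o))\big).
$$

Here $\mathbb P_b$ is the interior law given $b$. The inequality holds because the increasing events $A_x,A_y$ are positively correlated given $\phi(o)$.

The variable $\phi(o)$ has full support, since its neighbors can be arbitrarily low. The function $\mathbb P_b(A_x\mid\phi(o))$ is nondecreasing, vanishes below $b(x)$, and is positive above $b(x)$. The same holds for $y$. So the covariance is strictly positive.

The function $\operatorname{Cov}_b(\mathbf 1_{A_x},\mathbf 1_{A_y})$ is continuous in $b$ and invariant under adding constants. Call $B$ *good* if $g_e\le M$ on all its edges, and *bad* otherwise. By compactness, any two face centers of a good box are joined by a conductance of at least $\delta(M)>0$.

*Step 2: bad boxes are sparse.* Reflection in a hyperplane $\{x_i=4j\}$ preserves $\mu$. Given the values on its two fixed hyperplanes, the two halves of the torus are independent and identically distributed up to reflection. So $\mu$ is reflection positive. The chessboard estimate [4] gives, for every set $\mathcal S$ of boxes,

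$$
\mu(\text{all boxes in }\mathcal S\text{ are bad})\le\mu(\text{all boxes are bad})^{|\mathcal S|/(L/4)^d}.
$$

If all boxes are bad, then $\sum_eg_e\ge2^{-d}M(L/4)^d$. The Gamma tail bound shows that the right side is at most $\varepsilon^{|\mathcal S|}$, where $\varepsilon\to0$ as $M\to\infty$, uniformly in $L$.

*Step 3: resistance.* Let $B\ne B'$ lie in a common two-dimensional coordinate plane of the lattice of boxes, and let $x,y$ be face centers of $B,B'$. Lift this plane to $\mathbb Z^2$. Consider clusters of bad boxes, counting diagonal adjacency.

Fix $M$ large, and let $\ell=\lceil\log L\rceil$. By Step 2 and the Peierls bound, with probability at least $1/2$ all clusters have size at most $\ell$, and none contains or surrounds $B$ or $B'$. On this event, every lattice path from $B$ to $B'$ can be replaced by a path of good boxes within distance $C\ell$ of it, by following the outer boundaries of the clusters it meets.

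Choose a point uniformly on a segment of length $|B-B'|$ that bisects $BB'$ perpendicularly. Join it to $B$ and $B'$ by lattice approximations of straight segments. Replace this path by a self-avoiding path of good boxes as above. A box at distance $r$ from $\{B,B'\}$ is used with probability at most $C\ell/(1+r)$, and is never used if $r>CL$.

Consecutive boxes share a face center, so averaging over the path gives a unit flow from $x$ to $y$. Its energy is at most

$$
C\delta^{-1}\sum_{r\le CL}(1+r)\frac{\ell^2}{(1+r)^2}\le C(\log L)^3 .
$$

Projecting to the torus changes this by a bounded factor. By Thomson's principle, the same bound holds for $\langle v,(\operatorname{Hess}F)^{-1}v\rangle$, where $\langle v,\phi\rangle=\phi(x)-\phi(y)$. Now (6.1) gives $\operatorname{Var}_\mu(\phi(x)-\phi(y))\le C(\log L)^3$. The mean is zero by translation invariance.

Any two boxes are linked by at most $d$ pairs of the kind just considered. Every vertex is within bounded distance of a face center. Each $g_e$ is positive and log-concave with mean at most 2, so its second moment is bounded. The triangle inequality finishes the proof. ∎

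*Proof of Theorem 2.3.* By (5.3) we may assume that $n$ is even. Choose $L$ with $2n+2<L\le2n+10$. The $n$-move game from the origin then has the same law on $\mathbb T$ as on $\mathbb Z^d$.

Start (1.1) on $\mathbb T$ with $(h_{-1},h_0)$ distributed according to $\mu$. Every pair of consecutive levels then has law $\mu$, modulo constants. Log-concave variables have exponential tails on the scale of their $L^2$ norm. So Proposition 6.1 and a union bound give

$$
\|\max h_t-\min h_t\|_p\le C_p(\log L)^{5/2}.
$$

Let $\bar h_t$ be the spatial average of $h_t$. As in (3.2), for even $t$ the increment $\bar h_t-\bar h_{t-2}$ is the difference of two averages, each of $L^d/2$ i.i.d. $\mathrm{Exp}(1)$ variables. Hence $\|\bar h_n-\bar h_0\|_p\le C_pnL^{-d/2}\le C_p$.

Couple $V_n$ to this process by using the same prizes. Monotonicity in the terminal payoff gives

$$
|V_n|\le|\bar h_n-\bar h_0|+(\max h_n-\min h_n)+(\max h_0-\min h_0),
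$$

and the theorem follows. ∎

## References

[1] Angel, O., Ray, G. and Spinka, Y. (2026). A noisy min-max game on trees. arXiv:2605.11539.

[2] Attia, L., Lichev, L., Mitsche, D., Saona, R. and Ziliotto, B. (2024). Zero-sum random games on directed graphs. arXiv:2401.16252.

[3] Balázs, M., Cator, E. and Seppäläinen, T. (2006). Cube root fluctuations for the corner growth model associated to the exclusion process. *Electron. J. Probab.* **11** 1094–1132.

[4] Biskup, M. (2009). Reflection positivity and phase transitions in lattice spin models. In *Methods of Contemporary Mathematical Statistical Physics*. Lecture Notes in Math. **1970**. Springer.

[5] Bisi, E. and Zygouras, N. (2019). GOE and Airy$_{2\to1}$ marginal distribution via symplectic Schur functions. In *Probability and Analysis in Interacting Physical Systems*. Springer.

[6] Brascamp, H. J., Lieb, E. H. and Lebowitz, J. L. (1975). The statistical mechanics of anharmonic lattices. *Bull. Inst. Internat. Statist.* **46** 393–404.

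[7] Caputo, P., Labbé, C. and Lacoin, H. (2022). Spectral gap and cutoff phenomenon for the Gibbs sampler of $\nabla\varphi$ interfaces with convex potential. *Ann. Inst. Henri Poincaré Probab. Stat.* **58**.

[8] Devroye, L. and Kamoun, O. (1996). Random minimax game trees. In *Random Discrete Structures*. Springer.

[9] Garnier, G. and Ziliotto, B. (2023). Percolation games. *Math. Oper. Res.* **48**.

[10] Hall, P. and Heyde, C. C. (1980). *Martingale Limit Theory and Its Application*. Academic Press.

[11] Holroyd, A. E., Marcovici, I. and Martin, J. B. (2019). Percolation games, probabilistic cellular automata, and the hard-core model. *Probab. Theory Related Fields* **174** 1187–1217.

[12] Karlin, S. and Rinott, Y. (1980). Classes of orderings of measures and related correlation inequalities. I. *J. Multivariate Anal.* **10** 467–498.

[13] Kozlov, S. M. (1985). The method of averaging and walks in inhomogeneous environments. *Russian Math. Surveys* **40** 73–145.

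[14] Labbé, C., Laslier, B., Toninelli, F. and Zambotti, L. (2024). Convergence of dynamical stationary fluctuations. arXiv:2404.18803.

[15] Lyons, T. J. and Zheng, W. (1988). A crossing estimate for the canonical process on a Dirichlet space and a tightness result. *Astérisque* **157–158** 249–271.

[16] Magazinov, A. and Peled, R. (2022). Concentration inequalities for log-concave distributions with applications to random surface fluctuations. *Ann. Probab.* **50**. arXiv:2006.05393.

[17] Sire, C. (2008). Contest based on a directed polymer in a random medium. arXiv:0807.3779.
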